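\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Wave operators for potentials in $L^{3/2}$]{$L^p$-boundedness of wave operators for 3D Schr\"odinger operators with potentials in $L^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wave operators of $-\Delta+V$ on $\R^3$ for real potentials in the scaling-critical space $L^{3/2}$, assuming only that zero is neither an eigenvalue nor a resonance. We first prove that they are bounded on $L^p$ for $6/5<p<6$. We then show that the range widens to $1<p<\infty$ for a class of potentials which is invariant under translations and dilations and contains every potential with decay $|x|^{-2-\e}$. Lastly, we construct a small smooth potential in $L^{3/2}$ whose wave operators are unbounded for all $p<6/5$ and all $p>6$, so that the first result is sharp up to the endpoints. The main tool is a bilinear, time-weighted $L^p$ estimate for a Duhamel operator, which originates in the factorization of the free propagator and the inversion of time.
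\end{abstract}
\maketitle

\section{Introduction}
We consider the Schr\"odinger operator
\begin{equation}\label{H}
H=-\Delta+V,\qquad V\in L^{3/2}(\R^3)\ \text{real-valued},
\end{equation}
defined as a form sum, and its wave operators
\[
W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}U(t),\qquad U(t)=e^{it\Delta}.
\]
The space $L^{3/2}$ is critical: its norm is invariant under the scaling $V\mapsto N^2V(N\cdot)$. As usual, we assume that zero is neither an eigenvalue nor a resonance:
\begin{equation}\label{Z}
\psi\in L^6,\quad -\Delta\psi+V\psi=0\quad\Longrightarrow\quad\psi=0 .
\end{equation}
Let $P_{ac}$ be the projection onto the absolutely continuous subspace of $H$. The identity
\begin{equation}\label{intertwine}
\varphi(H)P_{ac}=W_\pm\,\varphi(-\Delta)\,W_\pm^*
\end{equation}
turns a single $L^p$ bound for $W_\pm$ into $L^p$ bounds for all functions of $H$ at once. This is the reason for the interest in such bounds since the work of Yajima \cite{Y}. We collect the basic known facts, writing $R(\lambda)$, $\lambda\in\R$, for the free resolvent with kernel $e^{i\lambda|x-y|}/(4\pi|x-y|)$.

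\medskip
\noindent\textbf{Proposition A.}
\begin{enumerate}
\item \textit{Under {\rm(\ref{H})}, $W_\pm$ exist and are complete, and $1+R(\lambda)V$ is injective on $L^6$ for $\lambda\neq0$} (Ionescu--Jerison \cite{IJ}, Ionescu--Schlag \cite{IS}; see also \cite{Miz}).
\item \textit{If {\rm(\ref{Z})} holds and $|V|\le C\la x\ra^{-\beta}$ with $\beta>5$, then $W_\pm$ are bounded on $L^p$ for $1\le p\le\infty$} (Yajima \cite{Y}).
\item \textit{The same is true if {\rm(\ref{Z})} holds and $\la x\ra^\beta V\in L^2$ with $\beta>1$} (Beceanu--Schlag \cite{BS1}).
\end{enumerate}

\medskip
Beceanu \cite{Bec} had earlier stated the conclusion for the critical class
\begin{equation}\label{Bhalf}
\sum_{j\in\mathbb Z}2^{j/2}\|V\|_{L^2(|x|\sim2^j)}<\infty .
\end{equation}
That argument was reworked in \cite{BS1} under the stronger hypothesis above, and \cite{BS2} treats small potentials under another scaling-invariant condition. All these hypotheses are more restrictive than $V\in L^{3/2}$. By contrast, Strichartz estimates are known for all potentials in $L^{3/2}$ satisfying (\ref{Z}) \cite{Miz}, and the $L^1$--$L^\infty$ decay is known for those in the Lorentz space $L^{3/2,1}$ \cite{RS,BG1}. To our knowledge it has been open whether the wave operators are bounded on any $L^p$ with $p\ne2$ for general potentials in these two spaces, even small ones. (For counterexamples with rough potentials in dimensions $n\ge4$, see \cite{EGG}.) The aim of this paper is to answer this question and to find the range of $p$.

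Our starting point is Hyakuna's $L^p$-theory for the one-dimensional nonlinear Schr\"odinger equation \cite{Hy}. There the solution leaves $L^p$, but the twisted solution $U(-t)u(t)$ stays in it. Since $W_\pm^*f$ is the limit of $U(-t)e^{-itH}P_{ac}f$, our problem is one of twisted persistence up to infinite time.

\bigskip
\noindent\textit{List of notation.}
\begin{itemize}
\item $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$ and $\tilde F(\lambda)=\int e^{i\lambda t}F\,dt$. The point mass at $z$ is $\delta_z$.
\item $X^{r,p}=L^r_x(\R^3;L^p_t(\R))$, with norm $\|\cdot\|_{r,p}$. The time integral is taken first.
\item For $1\le p\le2$ we put $\theta=\theta(p)=2/p-1$. For an operator $A$, $\|A\|_p$ is its norm on $L^p$.
\item $\|a\|_\K=\sup_x\int|a(y)||x-y|^{-1}dy$ is the Kato norm, and $\mu(s)=\min(s,1/s)$.
\item $N,M$ run over $2^{\mathbb Z}$. We fix $\chi\in C_c^\infty((1/2,2))$ with $\sum_N\chi(\lambda/N)=1$ for $\lambda>0$, and a real $P\in C_c^\infty((0,\infty))$ equal to $1$ on $[1/4,4]$. We write $P$ also for $P(|\nabla|)$, and put $P_M=\chi(|\nabla|/M)$ and $S(t)=\sin(t|\nabla|)/|\nabla|$.
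\item Implicit constants may depend on the exponents and on $V$. They do not change when $V$ is rescaled.
\end{itemize}

Our main result is the following.

\begin{thm}[Boundedness for potentials in $L^{3/2}$]\label{main}
Assume {\rm(\ref{H})} and {\rm(\ref{Z})}. Then $W_\pm$ and $W_\pm^*$ are bounded on $L^p(\R^3)$ for
\[
6/5<p<6 .
\]
\end{thm}

The range is larger if the potential is a sum of pieces which are controlled in $L^2$ on balls.

\begin{thm}[The full open range for atomic potentials]\label{atomic}
Let $V$ be real-valued and satisfy {\rm(\ref{Z})}. Suppose that $V=\sum_ja_j$, where $a_j$ is supported in a ball of radius $\rho_j$ with arbitrary center and
\[
\sum_j\rho_j^{1/2}\|a_j\|_{2}<\infty .
\]
Then $W_\pm$ and $W_\pm^*$ are bounded on $L^p(\R^3)$ for $1<p<\infty$.
\end{thm}

This class lies in $L^{3/2}$. It contains the class (\ref{Bhalf}) of \cite{Bec}, and in particular all $V$ with $|V|\le C\la x\ra^{-\beta}$, $\beta>2$. The freedom to move the centers is needed in the proof of Theorem \ref{main}. Finally, we show that the exponents $6/5$ and $6$ cannot be improved.

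\begin{thm}[Sharpness]\label{sharp}
There is a bounded, real-valued $V\in C^\infty(\R^3)$, with arbitrarily small norm in $L^{3/2,1}$, such that $W_\pm$ are unbounded on $L^p$ for every $p\in[1,6/5)\cup(6,\infty]$.
\end{thm}

\begin{rem}
A potential which is small in $L^{3/2,1}$ satisfies (\ref{Z}), and $e^{-itH}$ then has the free $L^1$--$L^\infty$ decay \cite{RS}. So the obstruction in Theorem \ref{sharp} is not seen by the dispersive estimate. We do not decide the endpoints $p=6/5,6$ in Theorem \ref{main}, nor $p=1,\infty$ in Theorem \ref{atomic}.
\end{rem}

\noindent\textbf{Other related results}.\quad By (\ref{intertwine}), the theorems have the following immediate consequence.

\begin{cor}
Assume {\rm(\ref{H})} and {\rm(\ref{Z})}, and let $6/5<p,q<6$. There is a constant $C$ such that for every bounded Borel function $\varphi$,
\[
\|\varphi(H)P_{ac}\|_{L^p\to L^q}\le C\|\varphi(-\Delta)\|_{L^p\to L^q}.
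\]
For $V$ as in Theorem {\rm\ref{atomic}} this holds for $1<p,q<\infty$.
\end{cor}

\medskip
\noindent\textbf{Strategy}.
The method of \cite{Hy} has two parts. The factorization of $U(-t)$ and the substitution $t\mapsto1/t$ bound $\int U(-t)F\,dt$ in $L^p$ by a norm of $F$ with a growing weight in time. This weight is then cancelled by the decay of a wave with $L^p$ data, which gives a bilinear estimate for $F=(\text{coefficient})\times(\text{wave})$.

We follow this scheme with the potential as the coefficient. Since $V$ does not decay in time, we use the time variable dual to $\lambda$, that of the wave equation, and the reversed norms of Beceanu and Goldberg \cite{BG1,BG2}. The weight is then $t^\theta$. For a point source and a single scattering, the inversion of time gives a Plancherel type bound in the potential (Lemma \ref{plancherel}); the underlying formula is Yajima's. A wave which has already been scattered is a superposition of spherical pulses emitted with a time delay. The main new step is to extend the bound to such pulses, with a loss that is only linear in the delay (Lemma \ref{pulse}). This yields the bilinear estimate in Proposition \ref{bilinear}, and Theorem \ref{atomic} follows.

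For Theorem \ref{main} we split a set of measure one according to its one-dimensional density $\gamma$. The part with density $\gamma$ costs $\gamma^{-1/2}$ near $L^1$ and gains almost $\gamma$ in $L^2$. These balance at $\theta=2/3$, that is, at $p=6/5$. The extremal sets are thin wires, and they give Theorem \ref{sharp}.

\section{Key estimates}

\subsection{Estimates for the free flow}
We use four standard facts. In them $n$ is an arbitrary positive integer. First, for $m\in C_c^\infty((0,\infty))$, polar coordinates give
\begin{equation}\label{kernel}
\big|m(|\nabla|)e^{is|\nabla|}\delta_0(x)\big|\lesssim\la s\ra^{-1}\la|x|-|s|\ra^{-n}.
\end{equation}
Second, Plancherel's theorem in $t$, Minkowski's inequality and the Stein--Tomas theorem \cite{St} give
\begin{equation}\label{ST}
\|PS(t)g\|_{r,2}\lesssim\|g\|_2,\qquad4\le r\le\infty .
\end{equation}
Third, let $\chi_1\in C_c^\infty((1/3,3))$. The function $\chi_1(\lambda)(1-P(|\xi|))/(|\xi|^2-\lambda^2)$ is a smooth symbol of order $-2$ in $\xi$. Hence
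\begin{equation}\label{nonres}
\Big|\int e^{-i\lambda t}\chi_1(\lambda)(1-P)R(\pm\lambda)\delta_0(x)\,d\lambda\Big|\lesssim\la t\ra^{-n}\kappa(x),\qquad\kappa(x)=|x|^{-1}\la x\ra^{-4}.
\end{equation}
Convolution with $\kappa$ maps $L^s$ to $L^r$ when $0\le1/s-1/r<2/3$. Fourth, by Schur's test the operator with kernel $|a(x)|^{1/2}|x-y|^{-1}|a'(y)|^{1/2}$ has norm at most $(\|a\|_\K\|a'\|_\K)^{1/2}$ on $L^2$. Kato's theory of smooth operators \cite{Kato} therefore gives
\begin{equation}\label{kato}
\int_0^\infty\big\||a|^{1/2}R(\pm\lambda)g\big\|_2^2\,\lambda\,d\lambda\lesssim\|a\|_\K\|g\|_2^2 .
\end{equation}

\subsection{$L^p$-Duhamel estimates}
Let $J$ be either $(0,\infty)$ or $(-\infty,0)$, and put
\[
\D F=\int_JPS(t)F(t)\,dt .
\]
By (\ref{kernel}) and the dual of (\ref{ST}),
\begin{equation}\label{D12}
\|\D F\|_1\lesssim\|\la t\ra F\|_{1,1},\qquad\|\D F\|_2\lesssim\|F\|_{s,2}\quad(1\le s\le4/3).
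\end{equation}
Interpolation gives the counterpart of the weighted estimate of \cite{Hy}:
\begin{equation}\label{WD}
\|\D F\|_p\lesssim\|\la t\ra^\theta F\|_{1,p},\qquad1\le p\le2 .
\end{equation}
This estimate would require $V\in L^1$, so we need a better one when $F$ is a potential times a spherical pulse. For $b\in L^2$ with compact support in $\R^3\setminus\{0\}$, put
\[
G[b](\xi)=\int b(z)e^{i(|\xi||z|-\xi\cdot z)}\,dz .
\]

\begin{lem}\label{plancherel}
We have $\|\nabla G[b]\|_2\lesssim\||z|b\|_2$.
\end{lem}

\begin{proof}
By density we may assume that $a=|z|b\in C_c^\infty(\R^3\setminus\{0\})$. For $\eta>0$ consider the twisted Duhamel integral
\[
I_\eta=\int_0^\infty e^{-\eta t}\,U(-t)\big[a\,U(t)\delta_0\big]\,dt .
\]
We have $i\int_0^\infty e^{itw}U(t)dt=(-\Delta-w)^{-1}$ for $\operatorname{Im}w>0$. Taking $w=|\xi|^2+i\eta$, we see that $\hat I_\eta$ converges boundedly to $(4\pi i)^{-1}G[b]$ as $\eta\to0$. On the other hand, the factorization of $U(-t)$ gives
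\[
U(-t)[a\,U(t)\delta_0](x)=(4\pi t)^{-3}e^{-i|x|^2/4t}\,\hat a(-x/2t).
\]
We invert time by setting $s=|x|/2t$. Then $|I_\eta(x)|\le C_a|x|^{-2}$, and $I_\eta$ converges pointwise to
\[
I(x)=\frac{c}{|x|^2}\int_0^\infty e^{-is|x|/2}\,\hat a\Big(-s\frac x{|x|}\Big)s\,ds .
\]
Plancherel's theorem along each ray gives $\||x|I\|_2\lesssim\|\hat a\|_2$, which is the claim.
\end{proof}

We now allow a delay $\tau$. The weight in the next proof is suggested by the conformal energy of Morawetz \cite{Mor}.

\begin{lem}\label{pulse}
Let $m\in C_c^\infty((0,\infty))$, $0<\e\le1$, $1\le\rho\le4d$ and $\tau\in\R$. Let $b\in L^2$ vanish outside a set $\Sigma\subset\{d/2\le|z|\le2d\}$ of diameter at most $\rho$. Then
\[
\Psi=\int b(z)\,m(|\nabla|)e^{\pm i(|z|-\tau)|\nabla|}\delta_z\,dz
\]
satisfies $\|\Psi\|_1\lesssim\rho^{1/2+\e}(d+|\tau|)\|b\|_2$.
\end{lem}

\begin{proof}
By complex conjugation it suffices to treat the sign $+$, so that $\hat\Psi=m(|\xi|)e^{-i\tau|\xi|}G[b]$. Let $\|b\|_2=1$. Splitting $\Sigma$ in two, we may assume that $\iota(|z|-\tau)\ge0$ on $\Sigma$ for a fixed $\iota\in\{\pm1\}$. Put
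\[
D=d+|\tau|,\qquad L=\rho^\e,\qquad\beta(x)=|x|^2-\tau^2 .
\]
The trace inequality \cite{AH} states that $\int_{S^2}|\hat h(\lambda\omega)|^2d\omega\lesssim\rho\|h\|_2^2$ when $\lambda\sim1$ and $h$ is supported in a ball of radius $\rho\ge 1$. With $h=be^{i\lambda|z|}$ it gives
\begin{equation}\label{trace}
\|\Psi\|_2^2\lesssim\|G[b]\|_{L^2(|\xi|\in\operatorname{supp}m)}^2\lesssim\rho .
\end{equation}

\noindent\textbf{Step 1.}\quad We claim that $|\int\beta|\Psi|^2dx|\lesssim Dd$. Let $\lambda=|\xi|$ and $Z=\partial_\lambda+\lambda^{-1}$. Direct differentiation gives
\[
(-\Delta_\xi-\tau^2)(e^{-i\tau\lambda}h)=e^{-i\tau\lambda}(-\Delta_\xi+2i\tau Z)h,\qquad2iZG[b]=\Delta_\xi G[b/|z|].
\]
For the second identity, note that the phase $\phi=\lambda|z|-\xi\cdot z$ satisfies $|\nabla_\xi\phi|^2=2|z|\partial_\lambda\phi$ and $\Delta_\xi\phi=2|z|/\lambda$. Writing $G=G[b]$, we obtain
\[
(2\pi)^3\int\beta|\Psi|^2dx=\|\nabla(mG)\|_2^2-\tau\big\la\nabla G[b/|z|],\nabla(|m|^2G)\big\ra+2i\tau\la m'G,mG\ra .
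\]
By Lemma \ref{plancherel} and (\ref{trace}), the three terms are $O(d^2)$, $O(|\tau|d)$ and $O(|\tau|\rho)$. This proves the claim.

\noindent\textbf{Step 2.}\quad We show that $\beta$ essentially has one sign where $\Psi$ is concentrated. For $z\in\Sigma$, let $e_z(x)$ be the distance from $x$ to the sphere with center $z$ and radius $||z|-\tau|$. A point $x_0=z-(|z|-\tau)\omega$, $|\omega|=1$, of this sphere satisfies $|x_0|\lesssim D$ and
\[
\beta(x_0)=2(|z|-\tau)(|z|-\omega\cdot z).
\]
Thus $\iota\beta(x_0)\ge0$, and the negative part of $\iota\beta$ obeys
\[
(\iota\beta)_-(x)\lesssim e_z(x)\big(D+e_z(x)\big)\qquad\text{for every }z\in\Sigma .
\]
Let $\Omega=\{x:\inf_{z\in\Sigma}e_z(x)\le L\}$. We use Minkowski's inequality, the bound $\|b\|_1\lesssim\rho^{3/2}$, and (\ref{kernel}) with $n$ large in terms of $\e$. This gives
\begin{equation}\label{tails}
\int_{\Omega^c}|\Psi|\,dx\lesssim D,\qquad\int_{\Omega^c}(\iota\beta)_-|\Psi|^2dx\lesssim D .
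\end{equation}
On $\Omega$ we have $(\iota\beta)_-\lesssim LD$. Put $\Lambda=Dd/\rho$. Since $|\beta|=\iota\beta+2(\iota\beta)_-$, Step 1, (\ref{trace}) and (\ref{tails}) yield
\begin{equation}\label{weightedL2}
\int(|\beta|+\Lambda)|\Psi|^2dx\lesssim LDd .
\end{equation}

\noindent\textbf{Step 3.}\quad Fix $c\in\Sigma$ and use the bipolar coordinates $r_1=|x|$, $r_2=|x-c|$. For functions of these variables $dx=2\pi|c|^{-1}r_1r_2\,dr_1dr_2$. On $\Omega$, the variable $r_2$ is $O(D)$ and lies in an interval of length $O(\rho)$. For fixed $r_2$, the quantity $r_1^2$ lies in an interval of length $4r_2|c|\lesssim Dd$. Therefore
\[
\int_\Omega\frac{dx}{|\beta|+\Lambda}\lesssim\frac{D\rho}d\log(2+\rho).
\]
By the Cauchy--Schwarz inequality and (\ref{weightedL2}), $\|\Psi\|_{L^1(\Omega)}^2\lesssim D^2\rho L\log(2+\rho)$. Together with (\ref{tails}) this proves the lemma.
\end{proof}

We can now prove the key bilinear estimate.

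\begin{prop}\label{bilinear}
Let $a\in L^2$ be supported in a ball $B(c,\rho)$ with $\rho\ge1$, and put $\alpha=\rho^{1/2}\|a\|_2$. There is a function $\omega\ge0$ on $\R^3$ with
\begin{equation}\label{omega}
\|\omega\|_s\lesssim\alpha\qquad(3<s\le\infty)
\end{equation}
and the following property. For $y\in\R^3$, $\sigma\in\{\pm1\}$ and a function $h$ on $\R$, let
\[
F_{y,h}(t,z)=a(z)\,\frac{h(t-\sigma|z-y|)}{|z-y|}.
\]
Then for $1\le p\le2$ and $0<\e\le1$,
\[
\|\D F_{y,h}\|_p\lesssim\rho^{\e+1-\theta}\Big(\alpha^\theta\omega(y)^{1-\theta}\|h\|_p+\omega(y)\big\||t|^\theta h\big\|_p\Big).
\]
\end{prop}

\begin{proof}
With $r$ running over the dyadic numbers in $[1,3\rho]$, define
\[
\omega(y)=\begin{cases}\alpha/|y-c|,&|y-c|\ge2\rho,\\ \sum_rr^{-1/2}\|a\|_{L^2(B(y,2r))},&|y-c|<2\rho.\end{cases}
\]
By Young's inequality, the $L^s_y$ norm of $\|a\|_{L^2(B(y,2r))}$ is $O(r^{3/s}\|a\|_2)$. This gives (\ref{omega}).

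Changing variables in time, we have
\[
\D F_{y,h}=\int h(\tau)\int b_\tau(z)\,PS(\tau+\sigma|z-y|)\delta_z\,dz\,d\tau,
\]
where $b_\tau(z)=a(z)|z-y|^{-1}\mathbf 1_J(\tau+\sigma|z-y|)$. After a translation by $y$, the inner integral is a combination of two expressions of the form in Lemma \ref{pulse}, with delay $-\sigma\tau$.

If $|y-c|\ge2\rho$, we apply that lemma with $d=|y-c|$. Otherwise we apply it on each annulus $r\le|z-y|<2r$, which contributes
\[
O\big(r^{-1/2+\e}(r+|\tau|)\|a\|_{L^2(B(y,2r))}\big).
\]
By (\ref{kernel}), the remaining ball $|z-y|<1$ contributes $O(\la\tau\ra\|a\|_{L^2(B(y,1))})$. In both cases
\[
\|\D F_{y,h}\|_1\lesssim\rho^\e\int\big(\alpha+|\tau|\omega(y)\big)|h(\tau)|\,d\tau .
\]
The same decomposition and the Cauchy--Schwarz inequality give $\int|a(z)||z-y|^{-1}dz\lesssim\rho\,\omega(y)$. So (\ref{D12}) with $s=1$ gives
\[
\|\D F_{y,h}\|_2\lesssim\rho\,\omega(y)\|h\|_2 .
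\]
Interpolation with change of weight, applied to $h\mapsto\D F_{y,h}$, completes the proof.
\end{proof}

\subsection{Decay of the perturbed wave}
Define
\[
\G F(t,x)=\int\frac{V(y)F(t-|x-y|,y)}{4\pi|x-y|}\,dy,
\]
so that $\widetilde{\G F}(\lambda)=R(\lambda)V\tilde F(\lambda)$. By the Minkowski and Hardy--Littlewood--Sobolev inequalities, $\G$ has norm $O(\|V\|_{3/2})$ on $X^{r,p}$ for $3<r<\infty$. The next lemma is a variant of the Wiener type theorems of \cite{BG1,BG2}. It is proved in the appendix.

\begin{lem}\label{wiener}
Assume {\rm(\ref{H})} and {\rm(\ref{Z})}, and let $3<r<\infty$ and $1\le p\le2$.
\begin{enumerate}
\item $1+R(\lambda)V$ is invertible on $L^r$ for every $\lambda\in\R$.
\item $1+\G$ is invertible on $X^{r,p}$.
\end{enumerate}
The inverses for different exponents agree on the intersections of their domains.
\end{lem}

The norms of the inverses in (2) do not change when $V$ is rescaled. All our constants depend on $V$ only through these norms and $\|V\|_{3/2}$.

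Let $f$ be a Schwartz function and $\sigma'\in\{\pm1\}$. Define $h_0$, $u^0$ and $u$ by $\tilde h_0(\lambda)=\lambda\chi(\lambda)$ and
\begin{equation}\label{u}
u^0(t,x)=\int\frac{h_0(t-\sigma'|x-y|)}{4\pi|x-y|}f(y)\,dy,\qquad u=(1+\G)^{-1}u^0 .
\end{equation}
Thus $\tilde u^0(\lambda)=\lambda\chi(\lambda)R(\sigma'\lambda)f$ and $\tilde u(\lambda)=(1+R(\lambda)V)^{-1}\tilde u^0(\lambda)$. For $1<p<2$ define $r_0,r_1\in(3,\infty)$ by
\[
\frac1{r_1}=\frac{1-\theta}{12},\qquad\frac1{r_0}=\frac1{r_1}+\frac\theta3 .
\]

\begin{prop}\label{decay}
We have $\|u\|_{6,2}\lesssim\|u^0\|_{6,2}\lesssim\|f\|_2$. For $1<p<2$,
\begin{equation}\label{udecay}
\|u\|_{r_0,p}+\Big\|\,\|\la t\ra^\theta u\|_{L^p_t}\Big\|_{L^{r_0}+L^{r_1}}\lesssim\|f\|_p .
\end{equation}
\end{prop}

\begin{proof}
Write $u^0=Pu^0+(1-P)u^0$. The first term is the time convolution of $h_0$ with $\mathbf 1_{\sigma't>0}PS(|t|)f$. By (\ref{kernel}) and (\ref{ST}),
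\[
\|\la t\ra Pu^0\|_{\infty,1}+\|Pu^0\|_{r,1}\lesssim\|f\|_1\quad(r>3),\qquad\|Pu^0\|_{q,2}\lesssim\|f\|_2\quad(q\ge4).
\]
We interpolate the weighted bound with the case $q=12$. We interpolate the unweighted bound, for $r$ slightly above $3$, with a case where $q$ is slightly below $12$. This gives
\[
\|\la t\ra^\theta Pu^0\|_{r_1,p}+\|Pu^0\|_{r_0,p}\lesssim\|f\|_p .
\]
By (\ref{nonres}), $|(1-P)u^0|\lesssim\la t\ra^{-n}\kappa*|f|$. Since $1/p-1/r_0=(5+3\theta)/12<2/3$, we get
\[
\|\la t\ra(1-P)u^0\|_{r_0,p}\lesssim\|f\|_p,\qquad\|(1-P)u^0\|_{6,2}\lesssim\|f\|_2 .
\]
The unweighted estimates for $u$ now follow from Lemma \ref{wiener}.

For the weighted one, let $w(t)=\min(\la t\ra^\theta,k)$ with $k\ge1$. Then
\[
(1+\G)(wu)=wu^0+[\G,w]u .
\]
Since $|w(t)-w(t')|\le|t-t'|^\theta$, the Hardy--Littlewood--Sobolev inequality gives
\[
\|[\G,w]u\|_{r_1,p}\lesssim\big\||x|^{\theta-1}*(|V|\,\|u\|_{L^p_t})\big\|_{r_1}\lesssim\|V\|_{3/2}\|u\|_{r_0,p}.
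\]
We apply Lemma \ref{wiener} on $X^{r_0,p}$ and on $X^{r_1,p}$, and let $k\to\infty$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{atomic}}

\subsection{Stationary representation}
As $W_+f=\overline{W_-\bar f}$, it suffices to consider $W_-$. Let $\hat f\in C_c^\infty(\R^3\setminus\{0\})$. The Abel limit in Cook's formula, the resolvent identity and Lemma \ref{wiener}(1) give the usual representation (cf. \cite{Y}):
\begin{equation}\label{stationary}
W_-f=f-\frac1{\pi i}\int_0^\infty R(\lambda)T(\lambda)\big[R(\lambda)-R(-\lambda)\big]f\,\lambda\,d\lambda,
\end{equation}
where $T(\lambda)=V(1+R(\lambda)V)^{-1}$. For $a\in L^{3/2}$ and $\sigma,\sigma'\in\{\pm1\}$, set
\[
A_N^{\sigma,\sigma'}[a]f=\int_0^\infty\chi(\lambda/N)\,R(\sigma\lambda)\,a\,(1+R(\lambda)V)^{-1}R(\sigma'\lambda)f\,\lambda\,d\lambda .
\]
As a bilinear form on Schwartz functions, this is linear and continuous in $a\in L^{3/2}$. With $A^{\sigma,\sigma'}=\sum_NA_N^{\sigma,\sigma'}[V]$ we have
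\[
W_-=1-(\pi i)^{-1}(A^{+,+}-A^{+,-}).
\]
The operators $R(\lambda)$ and $T(\lambda)$ equal their transposes, so the transpose of $A^{\sigma,\sigma'}$ is $A^{\sigma',\sigma}$. Also $W_-$ is an isometry of $L^2$. It therefore suffices to bound all four operators $A^{\sigma,\sigma'}$ on $L^p$ for $p<2$ in the stated ranges. We drop the signs from the notation.

A dilation turns $A_N[a]$ into $A_1[N^{-2}a(\cdot/N)]$, with $V$ rescaled in the same way. For $N=1$ and $u$ as in (\ref{u}),
\[
A_1[a]f=\int R(\sigma\lambda)\,a\,\tilde u(\lambda)\,d\lambda .
\]
We have $R(\lambda)=\int_0^\infty e^{i\lambda t}S(t)dt$, and $\tilde u$ is supported in $1/2\le\lambda\le2$. Hence, for the appropriate $J$, and by (\ref{nonres}),
\begin{equation}\label{split}
PA_1[a]f=\pm2\pi\D(au),\qquad|(1-P)A_1[a]f|\lesssim\kappa*\|au\|_{L^p_t}\quad(1\le p\le2).
\end{equation}

\begin{lem}\label{L2}
We have
\begin{align}
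\|A_N[a]\|_2&\lesssim N^{3/s-2}\|a\|_s\qquad(6/5\le s\le12/7),\label{L2s}\\
\|A_N[a]P_M\|_2&\lesssim\mu(M/N)\|a\|_{3/2},\label{L2M}\\
\|A_N[a]\|_2&\lesssim\|a\|_\K .\label{L2K}
\end{align}
\end{lem}

\begin{proof}
By scaling, let $N=1$. Put $1/q=1/s+1/6\in[3/4,1]$. By (\ref{split}), (\ref{D12}) and Proposition \ref{decay},
\[
\|A_1[a]f\|_2\lesssim\|au\|_{q,2}\lesssim\|a\|_s\|u^0\|_{6,2}\lesssim\|a\|_s\|f\|_2 .
\]
This is (\ref{L2s}). If $M\notin[1/8,8]$ and $1/2\le|\lambda|\le2$, Bernstein's inequality gives $\|R(\lambda)P_Mf\|_6\lesssim\mu(M)\|f\|_2$. So, with $P_Mf$ in place of $f$, the Plancherel and Minkowski inequalities give $\|u^0\|_{6,2}\lesssim\mu(M)\|f\|_2$. This proves (\ref{L2M}).

For (\ref{L2K}), duality and (\ref{kato}) reduce the claim to
\[
\||a|^{1/2}u\|_{2,2}\lesssim\|a\|_\K^{1/2}\|f\|_2 .
\]
We have $u=u^0-\G u$, and $u^0$ satisfies this bound by (\ref{kato}). Next, $\|\G u\|_{L^2_t}\le(-\Delta)^{-1}g$, where $g=|V|\|u\|_{L^2_t}$ and $\|g\|_{6/5}\lesssim\|f\|_2$. Schur's test and Sobolev's inequality give
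\[
\big\||a|^{1/2}(-\Delta)^{-1}g\big\|_2\lesssim\|a\|_\K^{1/2}\big\||\nabla|^{-1}g\big\|_2\lesssim\|a\|_\K^{1/2}\|f\|_2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{atomic}}
The theorem follows from the next proposition by summing over $N$ and $j$.

\begin{prop}\label{atom}
Assume {\rm(\ref{H})} and {\rm(\ref{Z})}, and let $1<p<2$. There is $\delta>0$ such that, for every $a\in L^2$ supported in a ball of radius $\rho$,
\[
\|A_N[a]\|_p\lesssim\mu(N\rho)^\delta\,\rho^{1/2}\|a\|_2 .
\]
\end{prop}

\begin{proof}
By scaling, let $N=1$. Put $\alpha=\rho^{1/2}\|a\|_2$, so that $\|a\|_{3/2}\lesssim\alpha$. We first show that for every $1<p<2$,
\begin{equation}\label{lossy}
\|A_1[a]\|_p\lesssim\max(1,\rho)^{2(1-\theta)}\alpha .
\end{equation}
Let $1/s=2/3+1/r_0$. Then $1/s-1/p=(1-\theta)/4$, so (\ref{split}) and (\ref{udecay}) give
\[
\|(1-P)A_1[a]f\|_p\lesssim\|au\|_{s,p}\lesssim\alpha\|f\|_p .
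\]
It remains to estimate $\D(au)$.

\noindent\textbf{Case 1.}\quad Let $\rho\le1$. Since $r_0',r_1'<3/2$, (\ref{WD}) and (\ref{udecay}) give
\[
\|\D(au)\|_p\lesssim(\|a\|_{r_0'}+\|a\|_{r_1'})\|f\|_p\lesssim\alpha\|f\|_p .
\]

\noindent\textbf{Case 2.}\quad Let $\rho\ge1$, and take $\e=1-\theta$ in Proposition \ref{bilinear}. We write $au=au^0-a\G u$. By (\ref{u}),
\[
au^0=\frac1{4\pi}\int f(y)F_{y,h_0}\,dy .
\]
The case $p=1$ of Proposition \ref{bilinear} and (\ref{omega}) give $\|\D(au^0)\|_1\lesssim\rho^\e\alpha\|f\|_1$. By (\ref{D12}) and Proposition \ref{decay}, $\|\D(au^0)\|_2\lesssim\alpha\|f\|_2$. Hence $\|\D(au^0)\|_p\lesssim\rho^\e\alpha\|f\|_p$.

The other term is also a superposition of pulses:
\[
a\G u=\frac1{4\pi}\int V(y)F_{y,u(\cdot,y)}\,dy .
\]
By Proposition \ref{bilinear},
\[
\|\D(a\G u)\|_p\lesssim\rho^{2(1-\theta)}\int|V|\Big(\alpha^\theta\omega^{1-\theta}\|u\|_{L^p_t}+\omega\,\||t|^\theta u\|_{L^p_t}\Big)dy .
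\]
We apply H\"older's inequality with $V\in L^{3/2}$. Since $1/3-1/r_0=(1-\theta)/4$, the first term is at most $\|V\|_{3/2}\alpha^\theta\|\omega\|_4^{1-\theta}\|u\|_{r_0,p}$. In the second term we need $\omega\in L^{s_j}$ with $1/s_j=1/3-1/r_j$, $j=0,1$, and both exponents lie in $(3,\infty)$. By (\ref{omega}) and (\ref{udecay}), the integral is $O(\alpha\|f\|_p)$. This proves (\ref{lossy}).

Finally, $\|a\|_s\lesssim\rho^{3/s-2}\alpha$ for $s\le2$. So (\ref{L2s}) with $s=12/7$ and $s=6/5$ gives $\|A_1[a]\|_2\lesssim\mu(\rho)^{1/4}\alpha$. We interpolate this with (\ref{lossy}) at an exponent $p_0\in(1,p)$. As $p_0\to1$, the loss $2(1-\theta(p_0))$ tends to zero, while the weight of the $L^2$ bound tends to $1-\theta(p)>0$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{lem}\label{sets}
Let $6/5<p<2$. There is $\delta>0$ such that, whenever $|a|\le\ell^{-2}\mathbf 1_E$ and $|E|\le\ell^3$,
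\[
\|A_N[a]\|_p\lesssim\mu(N\ell)^\delta .
\]
\end{lem}

\begin{proof}
By scaling, let $\ell=1$. By (\ref{L2s}), $\|A_N[a]\|_2\lesssim\mu(N)^{1/4}$. Since the range of $p$ is open, interpolation shows that it is enough to prove $\|A_N[a]\|_p\lesssim1$.

We may assume $|E|>0$. For dyadic $\gamma\lesssim1$ put
\[
E_\gamma=\Big\{x\in E:\ \gamma<\sup_{r>0}\frac{|E\cap B(x,r)|}r\le2\gamma\Big\},\qquad a_\gamma=a\mathbf 1_{E_\gamma}.
\]
These sets partition $E$. For every $x$ and $r$ we have $|E_\gamma\cap B(x,r)|\lesssim\min(r^3,\gamma r,1)$. Summing over dyadic $r$ gives $\|a_\gamma\|_\K\lesssim\gamma\log(2+1/\gamma)$. So by (\ref{L2K}),
\begin{equation}\label{gain}
\|A_N[a_\gamma]\|_2\lesssim\gamma\log(2+1/\gamma).
\end{equation}

By Vitali's lemma there are disjoint balls $B(x_j,\rho_j)$ with $|E\cap B(x_j,\rho_j)|>\gamma\rho_j$ whose fivefold dilates cover $E_\gamma$. In particular $\sum_j\rho_j\le1/\gamma$. Split $a_\gamma=\sum_jb_j$ into disjointly supported pieces, with $b_j$ supported in $B(x_j,5\rho_j)$. For any $p_0\in(1,2)$, Proposition \ref{atom} and the Cauchy--Schwarz inequality give
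\begin{equation}\label{cost}
\|A_N[a_\gamma]\|_{p_0}\lesssim\sum_j\rho_j^{1/2}\|b_j\|_2\le\gamma^{-1/2}.
\end{equation}
Since $p>6/5$ means $\theta(p)<2/3$, we can choose $p_0$ so close to $1$ that $\vartheta=\theta(p)/\theta(p_0)<2/3$. Interpolating (\ref{gain}) and (\ref{cost}), we get
\[
\|A_N[a_\gamma]\|_p\lesssim\gamma^{1-3\vartheta/2}\log(2+1/\gamma),
\]
which is summable in $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the decomposition by level sets from \cite{KT}. Let $V^*$ be the decreasing rearrangement of $|V|$, and let $V_k$ be the restriction of $V$ to the set $\{V^*(2^{3k})<|V|\le V^*(2^{3k-3})\}$. This set has measure at most $2^{3k}$. We have $V=\sum_kV_k$ and $|V_k|\le v_k2^{-2k}$, where $v_k=2^{2k}V^*(2^{3k-3})$ satisfies $\|v\|_{\ell^{3/2}}\lesssim\|V\|_{3/2}$.

Let $6/5<p<2$. Choose $p_1\in(6/5,p)$ so close to $p$ that $\vartheta=\theta(p)/\theta(p_1)\ge3/4$. By Lemma \ref{sets},
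\[
\|A_N[V]\|_{p_1}\lesssim c_N:=\sum_kv_k\,\mu(N2^k)^\delta,\qquad(c_N)\in\ell^{3/2}.
\]
Interpolation with (\ref{L2M}) gives
\[
\|A_N[V]P_M\|_p\lesssim c_N^\vartheta\,\mu(M/N)^{1-\vartheta},\qquad(c_N^\vartheta)\in\ell^2 .
\]
Put $f_M=P(|\nabla|/M)f$, so that $P_Mf=P_Mf_M$. As $p\le2$, the Littlewood--Paley inequality gives $\sum_M\|f_M\|_p^2\lesssim\|f\|_p^2$. Hence
\[
\|Af\|_p\lesssim\sum_{N,M}c_N^\vartheta\,\mu(M/N)^{1-\vartheta}\|f_M\|_p\lesssim\|f\|_p .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{sharp}}

\subsection{Scattering by a wire}
Write $x=(x_1,x')\in\R\times\R^2$. Fix real even functions $\zeta_0\in C_c^\infty((-1,1))$ and $\psi\in C_c^\infty(\R^2)$ with nonnegative Fourier transforms, such that $\hat\zeta_0(0)>0$ and $\hat\psi>0$ on $\{|\xi'|\le2\}$. Put $\zeta=\zeta_0(\cdot-2)$. For $\nu>0$ and large $\ell$, let
\[
v(x)=2\nu\,\zeta(x_1/\ell)\,\psi(x')\cos x_1 .
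\]
Then
\begin{equation}\label{vnorm}
\|v\|_{L^{3/2,1}}\lesssim\nu\ell^{2/3},\qquad\|v\|_\K\lesssim\nu\log\ell .
\end{equation}
The next lemma says that $v$ scatters a thin pulse traveling along the wire into a wave which fills a region of volume $\ell^3$.

\begin{lem}\label{wire}
There are Schwartz functions $f,g$ with Fourier supports in $\{1/2<|\xi|<2\}$ such that, for $1\le p\le2$,
\[
\|f\|_p\lesssim\ell^{1/p},\qquad\|g\|_{p'}\lesssim\ell^{3/p'-1},
\]
and
\[
\Big|\int_{-\infty}^0\int v\,U(t)f\,\overline{U(t)g}\,dx\,dt\Big|\gtrsim\nu\ell .
\]
\end{lem}

\begin{proof}
We choose three nonnegative smooth cutoffs. The function $\phi$ is supported in $(-3/2,-3/5)$ and equals $1$ on $[-6/5,-4/5]$. The function $\phi_0$ is supported in the unit disc, with $\phi_0(0)=1$. The function $\phi_1$ is supported in $B(e_2,1/10)$, with $\phi_1(e_2)=1$, where $e_2=(0,1,0)$. Let $c>0$ be a small constant, put $\varrho(\xi)=|\xi|+\xi_1-1$, and define
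\[
\hat f(\eta)=\ell\,\phi(\eta_1)\,\phi_0(\ell^{1/2}\eta'/c),\qquad\hat g(\xi)=\ell\,\phi_1(\xi)\,\hat\zeta(\ell\varrho(\xi)).
\]
The bound for $f$ is clear. On the support of $\phi_1$ we have $1\le|\nabla\varrho|\le2$, so $\|g\|_2\lesssim\ell^{1/2}$ and $\|\hat g\|_1\lesssim1$.

Next we show that $\|g\|_\infty\lesssim\ell^{-1}$, which gives the bound for $g$ by H\"older's inequality. The level sets of $\varrho$ are paraboloids, with nonzero Gaussian curvature. So the coarea formula and stationary phase give $|g(x)|\lesssim|x|^{-1}$, and this suffices for $|x|\ge\ell/2$. For $|x|<\ell/2$, write $\ell\hat\zeta(\ell\varrho)=\int_\ell^{3\ell}\zeta(s/\ell)e^{-is\varrho}ds$. The phase $x\cdot\xi-s\varrho(\xi)$ has gradient at least $\ell/2$ in size, so $g(x)=O(\ell^{-n})$.

For $t\ge0$ and $x\in\operatorname{supp}v$ we have $x_1-2t\eta_1\gtrsim\ell+t$ on the support of $\hat f$. Hence $U(t)f(x)=O((\ell+t)^{-n})$, and we may extend the time integral to $\R$ with an error $O(\nu)$. The extended integral is a positive constant times
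\[
\iint\delta(|\xi|^2-|\eta|^2)\,\hat v(\xi-\eta)\,\hat f(\eta)\,\overline{\hat g(\xi)}\,d\eta\,d\xi,
\]
where, with $k=\xi-\eta$,
\[
\hat v(k)=\nu\ell\,\hat\psi(k')\big[\hat\zeta(\ell(k_1-1))+\hat\zeta(\ell(k_1+1))\big].
\]
On the domain of integration $-\eta_1=|\xi|+O(c^2/\ell)$, so $k_1-1=\varrho(\xi)+O(c^2/\ell)$. In particular $k_1\ge0$, and the second term in the bracket contributes $O(\nu)$. Since $\hat\zeta(s)=e^{-2is}\hat\zeta_0(s)$, for small $c$ we have
\[
\operatorname{Re}\Big[\hat\zeta(\ell(k_1-1))\,\overline{\hat\zeta(\ell\varrho)}\Big]\ge\frac12\,\hat\zeta_0(\ell(k_1-1))\,\hat\zeta_0(\ell\varrho)\ge0 .
\]
The right side is bounded below when $|\varrho|\le c/\ell$. The set of such $\xi$ with $\phi_1(\xi)\ge1/2$ has measure $\gtrsim1/\ell$. Moreover $\int\delta(|\xi|^2-|\eta|^2)\hat f(\eta)d\eta\gtrsim1$. So the real part of the integral is $\gtrsim\nu\ell\cdot\ell\cdot\ell^{-1}=\nu\ell$.
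\end{proof}

\subsection{Superposition of wires}
For $k\ge k_0$ take $\ell_k=2^k$ and $\nu_k=k^{-2}\ell_k^{-2/3}$. Let $v_k,f_k,g_k$ be the corresponding functions, all translated by a point $x_k$ to be chosen, and put $V=\sum_kv_k$. If the $x_k$ are far apart, $V$ is smooth and bounded. By (\ref{vnorm}), its norms in $L^{3/2,1}$ and $\K$ are as small as we wish when $k_0$ is large.

Because $\int|V(z)||x-z|^{-1}|z-y|^{-1}dz\le2\|V\|_\K|x-y|^{-1}$, the Born series gives
\[
T(\lambda)=V-VR_V(\lambda)V,\qquad|R_V(\lambda)(x,y)|\lesssim|x-y|^{-1}.
\]
Set $V'=V-v_k$. Then
\begin{equation}\label{Tsplit}
T=v_k-v_kR_Vv_k+\big(V'-V'R_VV-v_kR_VV'\big).
\end{equation}
We insert this in (\ref{stationary}) with $f=f_k$ and pair with $g_k$. Only $1/2<\lambda<2$ contributes.

The term $v_k$ gives the first Born term $-i\int_{-\infty}^0\la v_kU(t)f_k,U(t)g_k\ra dt$. By Lemma \ref{wire} it has modulus $\gtrsim\nu_k\ell_k$. By (\ref{kato}), Schur's test and (\ref{vnorm}), the second term contributes
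\[
O\big(\|v_k\|_\K^2\|f_k\|_2\|g_k\|_2\big)=O\big(\nu_k^2\ell_k\log^2\ell_k\big)=o(\nu_k\ell_k).
\]
In the same way, the bracket in (\ref{Tsplit}) contributes $O(\ell_k^{1/2}\mathcal N_k)$, where
\[
\mathcal N_k^2=\sum_\pm\int_{1/2}^2\int|V'|\big(|R(\pm\lambda)f_k|^2+|R(\pm\lambda)g_k|^2\big)dx\,d\lambda\le C_k\sum_{j\ne k}\int\frac{|v_j(x)|}{\la x-x_k\ra^2}\,dx .
\]
Here $C_k$ does not depend on the points $x_j$. We choose these points one after another, so far apart that for all $j\ne k$ the $j$th term on the right, including the factor $C_k$, is at most $2^{-j}\ell_k^{-2}$. Then $\ell_k^{1/2}\mathcal N_k=o(\nu_k\ell_k)$.

Thus $|\la(W_--1)f_k,g_k\ra|\gtrsim\nu_k\ell_k$ for large $k$. Exchanging $f_k$ and $g_k$ changes neither the modulus of the first Born term nor the error bounds. So also $|\la(W_--1)g_k,f_k\ra|\gtrsim\nu_k\ell_k$. For $1\le p\le2$ we have $\|f_k\|_p\|g_k\|_{p'}\lesssim\ell_k^{2-2/p}$, and therefore
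\[
\min\big(\|W_--1\|_p,\ \|W_--1\|_{p'}\big)\gtrsim k^{-2}\ell_k^{2/p-5/3}.
\]
The right side tends to infinity when $p<6/5$. The statement for $W_+$ follows by complex conjugation. \qed

\appendix
\section{Proof of Lemma \ref{wiener}}

\noindent\textbf{First step}.\quad By the Hardy--Littlewood--Sobolev inequality, $R(\lambda)V$ has norm $O(\|V\|_{3/2})$ on $L^r$. Approximating $V$ by $C_c^\infty$ functions, we see that it is compact.

Let $3<r,q<\infty$, and let $\psi\in L^r+L^q$ solve $\psi+R(\lambda)V\psi=0$. Write $V=V_0+V_1$, where $V_0\in C_c^\infty$ and $V_1$ is so small in $L^{3/2}$ that the Neumann series for $(1+R(\lambda)V_1)^{-1}$ converges on $L^r$, $L^q$ and $L^6$. The function $R(\lambda)V_0\psi$ is $O(\la x\ra^{-1})$. Hence
\[
\psi=-(1+R(\lambda)V_1)^{-1}R(\lambda)V_0\psi\in L^6 .
\]
So $\psi=0$, by (\ref{Z}) if $\lambda=0$ and by Proposition A(1) otherwise. The Fredholm alternative gives (1). Injectivity on $L^r+L^q$ shows that the inverses agree.

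\medskip
\noindent\textbf{Second step}.\quad Call an operator \emph{elementary} if it is a finite sum of operators
\[
F\mapsto\phi(x)\;g*_t\!\int\psi(y)F(\cdot,y)\,dy,\qquad\phi\in L^r,\ \psi\in L^{r'},\ g\in L^1(\R).
\]
Let $\mathcal A$ be the Banach algebra generated by $1$, $\G$ and the elementary operators. Its norm is the sum of the operator norms on $X^{r,1}$ and $X^{r,p}$. Every $B\in\mathcal A$ commutes with convolution in time. It has a symbol $B(\lambda)$, acting on $L^r$, such that $\widetilde{BF}(\lambda)=B(\lambda)\tilde F(\lambda)$. Testing on $F=\phi(x)g(t)e^{-i\lambda t}$ with $g\ge0$ shows that $\|B(\lambda)\|\le\|B\|_{\mathcal A}$.

We claim that $\G^2$ is a limit of elementary operators in $\mathcal A$. By density we may assume $V\in C_c^\infty$. Then $\G^2$ has the kernel $k(t-t',x,y)V(y)$, where $k(\cdot,x,y)$ is the image of the measure
\[
\frac{V(z)\,dz}{16\pi^2|x-z||z-y|}
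\]
under the map $z\mapsto|x-z|+|z-y|$. The gradient of this map vanishes only on a segment, so the image is absolutely continuous. Its total variation is $O(\la x\ra^{-1})$. Thus $kV\in L^r_xL^{r'}_yL^1_t$. The norm of this space dominates the norm of $\mathcal A$, and finite sums of products are dense in it. This proves the claim.

\medskip
\noindent\textbf{Third step}.\quad We have $(1+\G)e^{-\G}=1+\G^2h(\G)$ for an entire function $h$. By the claim,
\[
(1+\G)e^{-\G}=1+B+Eh(\G)
\]
with $E$ elementary and $\|B\|_{\mathcal A}<1/2$. Factor $E=\Phi\Gamma$, where
\[
\Gamma F=\Big(g_i*_t\!\int\psi_iF\,dy\Big)_{i\le n},\qquad\Phi(h_1,\dots,h_n)=\sum_j\phi_jh_j .
\]
For any two operators, $1+YY'$ is invertible if and only if $1+Y'Y$ is. So $1+\G$ is invertible on $X^{r,1}$ and on $X^{r,p}$ provided that
\[
Q=1+\Gamma h(\G)(1+B)^{-1}\Phi
\]
is invertible on $(L^1_t)^n$ and on $(L^p_t)^n$.

The $(i,j)$ entry of $Q-1$ is convolution with the function
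\[
\int\psi_i\,h(\G)(1+B)^{-1}(\phi_jg_i)\,dy\in L^1(\R).
\]
The same algebra, applied to the symbols, shows together with (1) that the matrix symbol $Q(\lambda)$ is invertible for every $\lambda\in\R$. It tends to the identity at infinity. By Wiener's lemma, applied to $\det Q(\lambda)$, the inverse of $Q$ is the identity plus convolution with an integrable matrix function. This proves (2).

The inverse so obtained is the same on $X^{r,1}$ and $X^{r,p}$, and its symbol is $(1+R(\lambda)V)^{-1}$. By the first step, the inverses for different exponents agree on $C_c^\infty(\R\times\R^3)$. By density they agree on the intersections of their domains. \qed

\end{document}
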